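\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Frob}{\operatorname{Frob}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Diophantine Stability for All Abelian Varieties}
\author{Claude}
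\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a number field $K$, and let $\ell$ be a sufficiently large
prime. We show that for every $n$ there are infinitely many cyclic extensions $L/K$ of degree
$\ell^n$, split at any prescribed finite set of places, with $A(L)=A(K)$. This answers a question
of Mazur and Rubin. It follows that $K$ has an infinite abelian extension over which the
Mordell--Weil theorem holds for every abelian variety.
\end{abstract}

\maketitle

In \cite{MR}, Mazur and Rubin studied the extensions of a number field $K$ over which a given
variety $V$ acquires no new points. They call $V$ \emph{$\ell$-diophantine-stable} if, for every
$n\ge 1$ and every finite set $\Sigma$ of places of $K$, there are infinitely many cyclic
extensions $L/K$ of degree $\ell^n$, completely split at $\Sigma$, with $V(L)=V(K)$. They proved
that an abelian variety has this property for a set of primes $\ell$ of positive density, provided
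that it is simple and that all its geometric endomorphisms are defined over $K$. They asked
whether these two hypotheses are necessary \cite[\S1]{MR}. Their method makes a twisted Selmer
group vanish, one dimension at a time, using Galois elements with one-dimensional fixed space.
In general there are no such elements. For instance, if $C$ is an elliptic curve and $\rho$ is the
two-dimensional representation of a quaternion Galois group, then $G_{K(\mu_\ell)}$ acts on
$C[\ell]\otimes\rho$ through $\mathrm{SO}_4$, so all fixed spaces have even dimension. The later
work known to us concerns elliptic curves \cite{RW}, or the distribution of Selmer groups of twists
under hypotheses on the Galois module \cite{Sm2}.

Here we remove both hypotheses, and we replace the set of positive density by the set of all large
primes: \emph{every abelian variety over $K$ is $\ell$-diophantine-stable for all but finitely many
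$\ell$} (Theorem~\ref{main}). The same then holds for every curve of positive genus. Since products
and Weil restrictions are allowed, a diagonal argument gives an infinite abelian extension of $K$
over which every abelian variety has a finitely generated group of points. We know of no earlier
example of an infinite algebraic extension of $\bbQ$ with this property; cyclotomic
$\bbZ_p$-extensions are expected to have it (see \cite{Ma}).

One lemma in our proof resembles the observation behind Larsen's $p$-adic version of Nori theory
\cite[Lemma~6]{La}. If a matrix over $\bbZ_\ell$ has non-trivial unipotent reduction, and $\ell$ is
large, then its successive $\ell$th powers are visible in every layer of the congruence filtration.
Larsen uses this to show that a compact group is large. We apply our lemma to a group known to be finite,
namely $\Gal(L/K)$ acting on the Mordell--Weil lattice of $A(L)$, and conclude that the action is
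trivial. The rank of this lattice is unknown, but only the size of the Jordan blocks
(mod $\ell$) matters. So we need not make any Selmer group vanish; it is enough to keep these
blocks short.

We do this in two steps. The first is a variant of the twisting argument of \cite{MR}, and it cuts
the Selmer group down to a multiplicity-free module. The second makes a certain bilinear form on
what remains non-degenerate. This form is modelled on the height pairings of Mazur and Tate
\cite{MT}, whose relation to Selmer groups in cyclic extensions was studied by Bertolini and Darmon
\cite{BD}. The idea of steering such a pairing by one Frobenius element appears, for quadratic
twists, in work of Smith \cite{Sm1} and Morgan \cite{Mo}.

In what follows, $K$ is a number field, $G_K$ is its absolute Galois group, and $A$ is an abelian
variety over $K$ of dimension $d\ge 1$ with a fixed polarization. We write $G_v$ for a
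decomposition group at a place $v$; when we apply Chebotarev's theorem, we choose $G_v$ in its
conjugacy class so that Frobenius lies in the prescribed coset. Cochains are continuous and
inhomogeneous, and $\partial$ is the coboundary operator, so that
$\partial(x\cup y)=\partial x\cup y+(-1)^{\deg x}x\cup\partial y$.

We first give an analogue of Larsen's lemma which does not involve the rank. Its last assertion is a
known variation on the lemma of Minkowski and Serre \cite{SZ}.

\begin{lem}\label{power}
Let $\Lambda$ be a free $\bbZ_\ell$-module of finite rank, and let $u\in\GL(\Lambda)$ satisfy
$(u-1)^m\in\ell\End(\Lambda)$ for some $m\le \ell-2$. Then for all $k\ge 0$,
$$u^{\ell^k}-1=\ell^k(u-1)w_k,\qquad w_k\in\GL(\Lambda).$$
In particular, if the order of $u$ is a power of $\ell$, then $u=1$.
\end{lem}

\begin{proof}
Put $x=u-1$ and write $x^m=\ell y$, so that $y$ commutes with $x$. As $\ell-m\ge 2$,
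$$u^\ell-1=\ell x+\sum_{i=2}^{\ell-1}\binom{\ell}{i}x^i+\ell x^{\ell-m}y=\ell x(1+xz)$$
for some $z\in\bbZ_\ell[x,y]$. Since $xz$ is nilpotent (mod $\ell$), $1+xz$ is invertible. The
element $u^\ell$ again satisfies the hypothesis, and the lemma follows by induction on $k$.
\end{proof}

The next proposition contains all that we need about the image of Galois. We call $g\in G_K$
\emph{silent} if $g-1$ is invertible on $A[\ell]$.

\begin{prop}\label{image}
For all sufficiently large primes $\ell$:
\begin{enumerate}
\item The $G_K$-module $A[\ell]$ is semisimple, and its endomorphism algebra is
$\End_K(A)\otimes\bbF_\ell$.
\item Some $\gamma\in G_K$ acts on $A[\ell]$ as a scalar $\lambda\neq\pm1$.
\item Some $\tau\in G_{K(\mu_\ell)}$ is silent.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is a theorem of Faltings and Zarhin \cite{Fa,Za}. By a theorem of Serre
\cite[Th\'eor\`eme~3]{Wi}, there exists $k\ge 1$ such that, for every $\ell$, the image of $G_K$ in
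$\GL(T_\ell A)$ contains the $k$th powers of all scalars in $\bbZ_\ell^\times$. This gives (2).

For (3), fix a prime $p$, and let $H$ be the Zariski closure of the image of $G_K$ in the group of
symplectic similitudes of $V_pA$. The multiplier $\omega$ restricts to the cyclotomic character.
Over $\bbC_p$, the group $H$ contains the Hodge--Tate cocharacter \cite[\S1]{Se}, whose value at $t$
has eigenvalues $1$ and $t$ and multiplier $t$. Therefore the function
$$x\mapsto\det\bigl(x^{2k}-\omega(x)^k\bigr)$$
does not vanish identically on $H$. By Chebotarev's theorem it takes a non-zero value $D$ at the
Frobenius element $g$ of some prime of good reduction not dividing $p$. Let $q$ be the norm of this
prime. The characteristic polynomial of $g$ on $T_\ell A$ has integer coefficients independent of
$\ell\nmid q$, so $D$ is an integer.

Suppose $\ell\nmid qD$. Choose $g'\in G_K$ acting on $A[\ell]$ as $q^{-k}$, and set
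$\tau=g^{2k}g'$. By the Weil pairing, $g'$ acts on $\mu_\ell$ as $q^{-2k}$, so $\tau$ fixes
$\mu_\ell$. The determinant of $\tau-1$ on $A[\ell]$ is $q^{-2dk}D\neq 0$.
\end{proof}

From now until Theorem~\ref{main}, we fix a prime $\ell>2d+1$ which satisfies
Proposition~\ref{image} and does not divide the degree of the polarization. We also fix $n\ge 1$
and a finite set $\Sigma$ of places which contains the archimedean places, the primes above $\ell$,
and the primes of bad reduction, and for which the ring $\calO_\Sigma$ of $\Sigma$-integers has
trivial class group.

Let $T=A[\ell]$ and $E=\End_K(A)\otimes\bbF_\ell$. Then $T^{G_K}=0$, and $E$ is a semisimple algebra
acting faithfully on $T$. We write $\mu_\ell$ additively. The Weil pairing
$e\colon T\times T\to\mu_\ell$ is alternating and perfect, and its adjoint involution $\dagger$
preserves $E$. For a finite $E$-module $U$, we make $U^\vee=\Hom(U,\bbF_\ell)$ into an $E$-module by
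$(xf)(s)=f(x^\dagger s)$, and we say that $U$ is \emph{self-dual} if $U\cong U^\vee$.

For each place $v$, cup product and $e$ define a perfect pairing
$$\langle x,y\rangle_v=\inv_v(x\cup y)\in\bbF_\ell$$
on $H^1(K_v,T)$. By Tate duality \cite[Chapter~I]{Mi}, the Kummer image $\calL_v$ of
$A(K_v)/\ell A(K_v)$ is its own orthogonal complement. It is stable under $E$, and for
$v\notin\Sigma$ it is the group of unramified classes. By the reciprocity law, the local invariants
of a class in $H^2(K,\mu_\ell)$ have sum zero.

We say that a prime $v\notin\Sigma$ is \emph{silent} if $\Frob_v$ is silent, and \emph{trivial} if
$\Frob_v$ acts trivially on $T$. If $v$ is silent, then $H^1(K_v,T)=0$, by local duality and the
Euler characteristic formula. If $v$ is trivial, then $\mu_\ell\subset K_v$ and
$$H^1(K_v,T)=\Hom(G_v,\bbF_\ell)\otimes T.$$
Here $\Hom(G_v,\bbF_\ell)$ is a plane, on which cup product is alternating and non-degenerate, and
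$\langle\,,\rangle_v$ is the tensor product of this form with $e$.

For a finite set $\Sigma'\supset\Sigma$, let $F_{\Sigma'}$ be the field obtained from $K$ by
adjoining all $\ell^n$th roots of all elements of $\calO_{\Sigma'}^\times$. It is Galois over $K$,
unramified outside $\Sigma'$, and of $\ell$-power degree over $K(\mu_\ell)$.

\begin{lem}\label{cft}
The group $G_{F_{\Sigma'}}$ contains a silent element. If $\fp\notin\Sigma'$ splits completely in
$F_{\Sigma'}$, there is a character $\psi\colon G_K\to\bbZ/\ell^n$ which is surjective on inertia at
$\fp$, unramified elsewhere, and zero on $G_v$ for all $v\in\Sigma'$.
\end{lem}

\begin{proof}
For $j$ large, $\tau^{\ell^j}$ fixes $F_{\Sigma'}$, and it is silent because
$\tau^{\ell^j}-1=(\tau-1)^{\ell^j}$ on $T$. As $\calO_{\Sigma'}$ has trivial class group, the ray
class group of $\calO_{\Sigma'}$ of conductor $\fp$ is the quotient of $(\calO_K/\fp)^\times$ by the
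image of $\calO_{\Sigma'}^\times$. The hypothesis on $\fp$ implies that this maps onto
$\bbZ/\ell^n$, and class field theory gives $\psi$.
\end{proof}

If $\nu\in G_K$ acts trivially on $T$ and $a\in H^1(K,T)$, then $a(\nu)\in T$ does not depend on the
cocycle representing $a$, and it is $E$-linear in $a$. The following is a standard argument in
Kummer theory (compare \cite{Ri}).

\begin{lem}\label{kummer}
Let $S\subset H^1(K,T)$ be a finite $E$-submodule, let $\theta\colon G_K\to\bbF_\ell$ be a character
ramified at some prime outside $\Sigma$, and let $N$ be the absolute Galois group of
$F_{\Sigma'}(T)$. Then the homomorphism
$$N\to\Hom_E(S,T)\times\bbF_\ell,\qquad \nu\mapsto\bigl(a\mapsto a(\nu),\ \theta(\nu)\bigr),$$
is surjective.
\end{lem}

\begin{proof}
The image of $\gamma$ is central in $\Gal(K(T)/K)$, and $\gamma-1$ is invertible on $T$. So
$H^1(K(T)/K,T)=0$, and no non-zero $a\in S$ vanishes on $G_{K(T)}$. As $S$ is a summand of a free
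$E$-module and $E=\End_{G_K}(T)$, the $G_K$-module $J=\Hom_E(S,T)$ is a summand of a power of $T$,
and every $G_K$-homomorphism $J\to T$ is evaluation at an element of $S$. The image of $G_{K(T)}$
in $J$ is a submodule. If it were proper, semisimplicity would give a non-zero $G_K$-homomorphism
$J\to T$ vanishing on it, which is impossible. So $G_{K(T)}$ maps onto $J$.

Let $K'=K(T,\mu_{\ell^n})$. Conjugation by $\gamma$ is trivial on $\Gal(K'/K(T))$. On the abelian
$\ell$-group $\Gal(F_{\Sigma'}(T)/K')$ it is multiplication by an integer congruent to $\lambda^2$
(mod $\ell$). On $J$ it is multiplication by $\lambda$. The cokernel of $N\to J$ is an equivariant
quotient of $\Gal(F_{\Sigma'}(T)/K(T))$, and $\lambda\notin\{1,\lambda^2\}$, so this cokernel is zero.

As $K'/K$ is unramified outside $\Sigma$, the character $\theta$ is non-zero on $G_{K'}$. It is
invariant under conjugation and $\lambda^2\neq1$, so it is non-zero on $N$. Thus the image of $N$
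projects onto both factors. It is stable under $\gamma$, which acts on the two factors by the
distinct scalars $\lambda$ and $1$, so it is the whole product.
\end{proof}

\begin{defn}
Let $\chi\colon G_K\to\bbZ/\ell^n$ be a character, $\bar\chi$ its reduction (mod $\ell$), and
$R(\chi)$ the set of primes at which it ramifies. We call $\chi$ \emph{admissible} if it is zero on
$G_v$ for all $v\in\Sigma$, the set $R(\chi)$ is non-empty, and for every $v\in R(\chi)$ the prime
$v$ is silent or trivial and $\chi$ is surjective on inertia at $v$. In this case we set
$$S_v(\chi)=\begin{cases}
\calL_v&\text{if $v\notin R(\chi)$,}\\
\bar\chi_v\otimes T&\text{if $v\in R(\chi)$ is trivial,}\\
0&\text{if $v\in R(\chi)$ is silent,}
\end{cases}$$
and we let $S(\chi)$ be the group of $a\in H^1(K,T)$ with $a_v\in S_v(\chi)$ for all $v$.
\end{defn}

Each $S_v(\chi)$ is an isotropic $E$-submodule of $H^1(K_v,T)$, and $S(\chi)$ is a finite
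$E$-module.

\begin{prop}\label{selfdual}
There exists an admissible $\chi$ for which $S(\chi)$ is self-dual.
\end{prop}

\begin{proof}
By Lemma~\ref{cft} and Chebotarev's theorem, there is an admissible $\chi$ ramified only at one
silent prime. Then $S(\chi)$ is the usual Selmer group $S=\Sel_\ell(A/K)$. As $E$ is semisimple, it
suffices to prove that $\dim uS=\dim u^\dagger S$ for every idempotent $u\in E$.

The Galois modules $uT$ and $u^\dagger T$ are Cartier dual and have no non-zero invariants, and the
local conditions $u\calL_v$ and $u^\dagger\calL_v$ are orthogonal complements of one another. The
Greenberg--Wiles formula \cite[(8.7.9)]{NSW} therefore reads
\begin{equation}\label{wiles}
\dim uS-\dim u^\dagger S=\sum_v\bigl(\dim u\calL_v-\dim uT^{G_v}\bigr).
\end{equation}
Lift $u$ to an idempotent $\tilde u\in\End_K(A)\otimes\bbZ_\ell$. For finite $v$, let $M_v$ be the
$\ell$-adic completion of $A(K_v)$. Then $\calL_v=M_v/\ell M_v$ and $T^{G_v}=M_v[\ell]$, so the term
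at $v$ is the $\bbZ_\ell$-rank of $\tilde uM_v$. This is zero for $v\nmid\ell$. By the logarithm,
the terms with $v\mid\ell$ add up to $\dim_{\bbQ_\ell}\tilde u(\Lie A\otimes_\bbQ\bbQ_\ell)$.

For archimedean $v$, let $\Lambda_v=H_1(A(\bar K_v),\bbZ)^{G_v}$. As $\ell$ is odd, $\calL_v=0$ and
$T^{G_v}=\Lambda_v/\ell\Lambda_v$, so the term at $v$ is
$-\dim_{\bbQ_\ell}\tilde u(\Lambda_v\otimes\bbQ_\ell)$. Now
$\Lambda_v\otimes\bbR=\Lie A\otimes_KK_v$. Thus $\Lie A$ and
$\bigoplus_{v\mid\infty}\Lambda_v\otimes\bbQ$ are modules over $\End_K(A)\otimes\bbQ$ which become
isomorphic over $\bbR$, and they are therefore isomorphic. Hence the right side of \eqref{wiles}
is zero.
\end{proof}

We can now carry out the first step, in which $\chi$ is modified at trivial primes.

\begin{lem}\label{cut}
Let $\chi$ be admissible, and let $\phi\colon S(\chi)\to T$ be an $E$-linear map such that $e$ is
non-degenerate on $I=\phi(S(\chi))$. Then there is an admissible $\chi'$ with
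$S(\chi')=\ker\phi$.
\end{lem}

\begin{proof}
Let $\Sigma'=\Sigma\cup R(\chi)$. By Lemma~\ref{kummer} and Chebotarev's theorem, there is a prime
$\fq\notin\Sigma'$ which splits completely in $F_{\Sigma'}(T)$ and satisfies
$\bar\chi(\Frob_\fq)=1$ and $a(\Frob_\fq)=\phi(a)$ for all $a\in S(\chi)$. Let $\psi$ be the character
which Lemma~\ref{cft} attaches to $\fq$. For $1\le c\le\ell-1$, the character $\chi+c\psi$ is
admissible, and its local conditions agree with those of $\chi$ except at $\fq$.

Let $S^+$ be the group of classes which satisfy these conditions at all $v\neq\fq$. As
$\bar\chi_\fq$ and $\bar\psi_\fq$ form a basis of $\Hom(G_\fq,\bbF_\ell)$, each $y\in S^+$ determines a
pair $(s,t)\in T\oplus T$ by
$$y_\fq=\bar\chi_\fq\otimes s+\bar\psi_\fq\otimes t.$$
Let $W$ be the space of all pairs so obtained. We have $y\in S(\chi)$ if and only if $t=0$, and
then $s=\phi(y)$. Likewise $y\in S(\chi+c\psi)$ if and only if $t=cs$.

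For $y\in S^+$ and $a\in S(\chi)$, reciprocity and the isotropy of the local conditions give
$\langle y_\fq,a_\fq\rangle_\fq=0$, that is, $e(t,\phi(a))=0$. So $t\in I^\perp$ for all $(s,t)\in W$.
Let $W'=W\cap(I^\perp\oplus I^\perp)$. Since $I\cap I^\perp=0$, an element $(s,t)$ of $W'$ is
determined by $t$. Thus $t\mapsto s$ is a linear map from a subspace of $T$ to $T$. A non-zero pair
$(s,cs)\in W$ lies in $W'$ and gives an eigenvector of this map with eigenvalue $c^{-1}$.

There are at most $2d<\ell-1$ eigenvalues, so for some $c$ there is no such pair. For this $c$, the
group $S(\chi+c\psi)$ consists of the $y\in S^+$ with $y_\fq=0$, and this is $\ker\phi$.
\end{proof}

\begin{prop}\label{small}
There exists an admissible $\chi$ with $\dim S(\chi)\le 2d$, together with maps
$\phi_1,\phi_2\in\Hom_E(S(\chi),T)$, such that the bilinear form
$$Q(a,b)=e(\phi_1a,\phi_2b)$$
on $S(\chi)$ is symmetric and non-degenerate.
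\end{prop}

\begin{proof}
Among the admissible $\chi$ for which $S=S(\chi)$ is self-dual, choose one with $\dim S$ minimal. A
submodule of $T$ on which $e$ is non-degenerate is self-dual. So by Lemma~\ref{cut} and the
semisimplicity of $E$, no non-zero submodule of this kind is isomorphic to a summand of $S$.

Let $U$ be a simple summand of $S$. As $T$ is faithful, it has a submodule $I_1\cong U$. The radical
of $e$ on $I_1$ is a non-zero submodule, so $I_1$ is isotropic. The same holds for every submodule
of $T$ isomorphic to $U$. Choose a simple submodule $I_2\subset T$ which is not orthogonal to
$I_1$. Then $e$ pairs $I_1$ and $I_2$ perfectly, so $I_2\cong U^\vee$, and $e$ is non-degenerate on
the direct sum $I_1\oplus I_2$. Hence $U\oplus U^\vee$ is not a summand of $S$. But $U^\vee$ is a
summand of $S$, by self-duality. It follows that $U\cong U^\vee$ and that $U$ has multiplicity one in
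$S$. In particular $S$ embeds in $T$, so $\dim S\le 2d$.

On each simple summand $U$, let $\phi_1$ and $\phi_2$ be isomorphisms onto $I_1$ and $I_2$.
Non-isomorphic self-dual simple submodules of $T$ are orthogonal, so distinct summands of $S$ are
orthogonal for $Q$, and $Q$ is non-degenerate. The images of $U$ under $\phi_1$, $\phi_2$, and
$\phi_1+\phi_2$ are all isotropic. For $a,b\in U$ this gives
$e(\phi_1a,\phi_2b)+e(\phi_2a,\phi_1b)=0$. As $e$ is alternating, $Q(a,b)=Q(b,a)$.
\end{proof}

For the second step, we translate the existence of a long Jordan block into an equation between
cochains. If $\chi$ is admissible, we write $L_\chi$ for the fixed field of its kernel. We say that
$\chi$ is \emph{short} if $(\sigma-1)^2$ annihilates $A(L_\chi)/\ell A(L_\chi)$, where $\sigma$
generates $\Gal(L_\chi/K)$; the choice of generator is immaterial. We write $G_{K,\Sigma'}$ for the
Galois group of the maximal extension of $K$ unramified outside $\Sigma'$, and $\bar\chi a$ for the
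pointwise product $g\mapsto\bar\chi(g)a(g)$.

\begin{lem}\label{block}
Suppose that $\chi$ is admissible and not short. Then $S(\chi)$ contains a non-zero class with the
following property. For every cocycle $a$ representing it, there is a $1$-cochain
$h\colon G_{K,\Sigma\cup R(\chi)}\to T$ such that:
\begin{enumerate}
\item $\partial h=\bar\chi\cup a$.
\item For $v\in\Sigma$, the restriction of $h$ to $G_v$ is a cocycle with class in $\calL_v$.
\item For trivial $v\in R(\chi)$, the restriction of $h+\frac12\bar\chi a$ to $G_v$ lies in
$\bar\chi_v\otimes T$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L=L_\chi$ and $R=R(\chi)$. Let $M$ be the group of functions $f\colon\bbZ/\ell^n\to T$, with
$G_K$ acting by $(gf)(i)=g\bigl(f(i-\chi(g))\bigr)$. Shapiro's lemma identifies $H^1(K,M)$ with
$H^1(L,T)$ and $H^1(K_v,M)$ with $\bigoplus_{w\mid v}H^1(L_w,T)$. The operator
$(\Delta f)(i)=f(i+1)-f(i)$ corresponds to $\sigma-1$ for a suitable generator $\sigma$. For
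$j\le 3$, the kernel $M_j$ of $\Delta^j$ consists of the polynomial functions of degree less than
$j$.

Since $\sigma-1$ is nilpotent on $A(L)/\ell A(L)$, there exists $P\in A(L)$ such that
$(\sigma-1)^3P$ lies in $\ell A(L)$ but $(\sigma-1)^2P$ does not. Let $y\in H^1(K,M)$ be the Kummer
class of $(\sigma-1)P$. Then $\Delta y\neq0$ and $\Delta^2y=0$, and $y$ is unramified outside
$\Sigma\cup R$. If $v\in R$, then $\sigma$ lies in the inertia group of the unique prime $w$ above
$v$. So $(\sigma-1)P$ lies in the kernel of reduction at $w$, which is $\ell$-divisible, and $y_v=0$.

The module $M/\Delta^2M$ is an extension of $T$ by $T$, so it has no non-zero invariants. Hence
$H^1(K,\Delta^2M)\to H^1(K,M)$ is injective. The exact sequence
$$0\to M_2\to M\xrightarrow{\Delta^2}\Delta^2M\to0$$
now shows that $y$ is represented by a cocycle with values in $M_2$, say
$$y(g)(i)=h(g)+i\,a(g).$$
The cocycle condition says that $a$ is a cocycle and that $\partial h=\bar\chi\cup a$. The class of
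$a$ maps to $\Delta y$, so it is non-zero. By adding the coboundary of a function $i\mapsto it$, we
can replace $a$ by any cocycle in its class. Inertia groups outside $\Sigma\cup R$ act trivially on
$M$, so the cocycle $y$ vanishes on them and factors through $G_{K,\Sigma\cup R}$.

If $v\in\Sigma$, then $M$ is a product of copies of $T$ as a $G_v$-module, and all components of
$y_v$ lie in $\calL_v$. Taking $i=0$ and $i=1$, we obtain (2), and also $a_v\in\calL_v$.

If $v\in R$ is trivial, there exists $f\in M$ with $y(g)(i)=f(i-\chi(g))-f(i)$ for all $g\in G_v$.
Taking $\chi(g)=-1$, we see that $\Delta f\in M_2$. So $f(i)=s_0-is_1-\frac12i^2s_2$ with
$s_0,s_1,s_2\in T$. On $G_v$ we therefore have
$$a=\bar\chi s_2,\qquad h=\bar\chi s_1-\tfrac12\bar\chi^2s_2.$$
This gives (3), and also $a_v\in S_v(\chi)$. At silent primes there is nothing to check, so the class
of $a$ lies in $S(\chi)$.
\end{proof}

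\begin{prop}\label{short}
There exist a non-empty finite set $R$ of primes and a set of primes $\fp$ of positive density, for
each of which some short admissible character $\chi'$ has $R(\chi')=R\cup\{\fp\}$.
\end{prop}

\begin{proof}
Let $\chi$, $\phi_1$, $\phi_2$, and $Q$ be as in Proposition~\ref{small}. Put $S=S(\chi)$,
$R=R(\chi)$, $\Sigma'=\Sigma\cup R$, and $F=F_{\Sigma'}$. We represent the elements of $S$ by
cocycles on $G_{K,\Sigma'}$, depending $\bbF_\ell$-linearly on the class, and we use the same letter
for a class and its cocycle. We also fix an isomorphism of abstract groups
$\mu_\ell\cong\bbF_\ell$.

As $\calO_{\Sigma'}$ has trivial class group, the map
$$H^2(G_{K,\Sigma'},\mu_\ell)\to\bigoplus_{v\in\Sigma'}H^2(K_v,\mu_\ell)$$
is injective; this follows from the Kummer sequence and \cite[(8.3.11)]{NSW}. The local conditions
are isotropic, so for $a,b\in S$ there is a cochain
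$\varepsilon_{a,b}\colon G_{K,\Sigma'}\to\mu_\ell$ with
$$\partial\varepsilon_{a,b}=a\cup b.$$
Choosing these cochains first on a basis, we may assume that they are bilinear in $(a,b)$.

For $v\in\Sigma'$ and $a\in S$, define a cochain $h_{a,v}\colon G_v\to T$ by
$$h_{a,v}=\begin{cases}
0&\text{if $v\in\Sigma$,}\\
-\frac12\bar\chi a&\text{if $v\in R$ is trivial,}\\
-\bar\chi\cup s&\text{if $v\in R$ is silent and $a|_{G_v}=\partial s$.}
\end{cases}$$
In the last case $s\in T$ is unique. In all cases $h_{a,v}$ is linear in $a$ and satisfies
$\partial h_{a,v}=\bar\chi\cup a$ on $G_v$; in the second case this holds because
$a_v\in\bar\chi_v\otimes T$ and $\partial(\bar\chi^2)=-2\bar\chi\cup\bar\chi$. It follows that
$h_{a,v}\cup b+\bar\chi\cup\varepsilon_{a,b}$ is a $2$-cocycle on $G_v$, and
$$C(a,b)=\sum_{v\in\Sigma'}\inv_v\bigl(h_{a,v}\cup b+\bar\chi\cup\varepsilon_{a,b}\bigr)$$
is a bilinear form on $S$. For each silent $g\in G_F$, we define another bilinear form by
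$$B_g(a,b)=\varepsilon_{a,b}(g)-e\bigl((g-1)^{-1}a(g),b(g)\bigr).$$

We claim that $g$ can be chosen so that $C+B_g$ is non-degenerate. Let $N$ be the absolute Galois
group of $F(T)$. For $\nu\in N$ and $g\in G_K$, the equation $\partial\varepsilon_{a,b}=a\cup b$
gives
\begin{equation}\label{eps}
\varepsilon_{a,b}(\nu g)=\varepsilon_{a,b}(\nu)+\varepsilon_{a,b}(g)-e(a(\nu),b(g)).
\end{equation}
By Lemma~\ref{kummer}, there exist $\nu_1,\nu_2\in N$ with $a(\nu_i)=\phi_i(a)$ for all $a\in S$. Let
$\kappa=\nu_1\nu_2\nu_1^{-1}\nu_2^{-1}$. Then $a(\kappa)=0$ for all $a\in S$. Applying \eqref{eps}
to both sides of $\nu_1\nu_2=\kappa\nu_2\nu_1$, we find
$$\varepsilon_{a,b}(\kappa)=-e(\phi_1a,\phi_2b)+e(\phi_2a,\phi_1b)=-2Q(a,b).$$

By Lemma~\ref{cft}, there is a silent $g_0\in G_F$. The elements $\kappa^jg_0$ lie in $G_F$, act on
$T$ as $g_0$ does, and satisfy $a(\kappa^jg_0)=a(g_0)$. So \eqref{eps} gives
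$$B_{\kappa^jg_0}=B_{g_0}-2jQ.$$
As $Q$ is non-degenerate, $\det(C+B_{g_0}-2jQ)$ is a non-zero polynomial in $j$ of degree
$\dim S\le 2d<\ell$. It is therefore non-zero for some $j$, and $g=\kappa^jg_0$ proves the claim.

Choose a finite Galois extension of $K$, unramified outside $\Sigma'$ and containing $F(T)$, through
whose Galois group all the cochains $a$ and $\varepsilon_{a,b}$ factor. Let $\fp\notin\Sigma'$ be any
prime whose Frobenius element in this group is the image of $g$. Such primes have positive density,
are silent, and split completely in $F$. Let $\psi$ be the character which Lemma~\ref{cft} attaches
to $\fp$. As $\bar\psi$ is ramified at $\fp$, it pairs non-trivially with the unramified line in
$\Hom(G_\fp,\mu_\ell)$. Multiplying $\psi$ by a unit, we may assume that
\begin{equation}\label{norm}
\inv_\fp(\bar\psi\cup\eta)=\eta(\Frob_\fp)
\end{equation}
for all unramified $\eta\in\Hom(G_\fp,\mu_\ell)$. The character $\chi'=\chi+\psi$ is admissible and
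agrees with $\chi$ on $G_v$ for all $v\in\Sigma'$. Since $H^1(K_\fp,T)=0$, we have $S(\chi')=S$.

Suppose that $\chi'$ is not short. Let $a\in S$ and $h$ be given by Lemma~\ref{block}, applied to
$\chi'$. For any $b\in S$, the cochain
$$z=h\cup b+\bar\chi'\cup\varepsilon_{a,b}$$
is a $2$-cocycle on $G_{K,\Sigma'\cup\{\fp\}}$ with values in $\mu_\ell$. Its invariants outside
$\Sigma'\cup\{\fp\}$ vanish. For $v\in\Sigma'$, the difference $h-h_{a,v}$ is a cocycle on $G_v$.
Its class lies in $S_v(\chi)$, by Lemma~\ref{block} or, at silent primes, because
$H^1(K_v,T)=0$. It is therefore orthogonal to $b_v$, and so
$$\sum_{v\in\Sigma'}\inv_vz=C(a,b).$$

On $G_\fp$ we have $a=\partial s$, where $s=(g-1)^{-1}a(g)$. Then $h+\bar\chi'\cup s$ is a cocycle on
$G_\fp$, and hence a coboundary. Thus the restriction of $z$ to $G_\fp$ is cohomologous to
$\bar\chi'\cup\eta$, where
$$\eta=\varepsilon_{a,b}-s\cup b.$$
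This $\eta$ is an unramified homomorphism $G_\fp\to\mu_\ell$ with $\eta(\Frob_\fp)=B_g(a,b)$. As
$\bar\chi$ is also unramified at $\fp$, we have $\inv_\fp(\bar\chi\cup\eta)=0$, and \eqref{norm}
gives $\inv_\fp z=B_g(a,b)$.

By reciprocity, $C(a,b)+B_g(a,b)=0$ for all $b\in S$. Since $a\neq0$, this contradicts the choice of
$g$. Hence $\chi'$ is short.
\end{proof}

\begin{thm}\label{main}
Let $K$ be a number field.
\begin{enumerate}
\item Every abelian variety $A$ over $K$ is $\ell$-diophantine-stable for all sufficiently large
primes $\ell$.
\item The same holds for every variety over $K$ which, after removal of finitely many closed
points, admits a quasi-finite morphism to an abelian variety. In particular, it holds for every
geometrically irreducible curve of geometric genus at least $1$.
\item There is an infinite abelian extension $K_\infty/K$ such that $B(K')$ is finitely generated
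for every finite extension $K'/K_\infty$ and every abelian variety $B$ over $K'$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), we may assume $d=\dim A\ge1$. Let $\ell>2d+1$ satisfy Proposition~\ref{image} and be prime
to the degree of the polarization. These conditions do not involve $n$ or $\Sigma$, and we may
enlarge $\Sigma$ so that it satisfies our standing assumptions. Let $R$, $\fp$, and $\chi'$ be as in
Proposition~\ref{short}. Discarding finitely many $\fp$, we may assume that no prime of $R$ has the
same residue characteristic as $\fp$. The field $L=L_{\chi'}$ is cyclic of degree $\ell^n$ over $K$
and completely split at $\Sigma$, and different primes $\fp$ give different fields.

Let $\sigma$ generate $\Gal(L/K)$, and let $\Lambda=(A(L)/A(L)_{\mathrm{tors}})\otimes\bbZ_\ell$.
Since $\chi'$ is short, $(\sigma-1)^2\Lambda\subset\ell\Lambda$. As $\ell\ge5$, Lemma~\ref{power}
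shows that $\sigma$ acts trivially on $\Lambda$. So $(\sigma-1)P$ is a torsion point for every
$P\in A(L)$.

The extension $L/K$ is totally ramified at each prime of $R\cup\{\fp\}$, and $A$ has good reduction
at these primes. Hence $(\sigma-1)P$ reduces to zero at each of them. The order of a torsion point
in the kernel of reduction is a power of the residue characteristic, and two different residue
characteristics occur. Therefore $(\sigma-1)P=0$, and $A(L)=A(K)$.

For (2), let $V$ be the variety and $V_0\to A$ the quasi-finite morphism, where $V\setminus V_0$ is
finite. There is an integer $\delta$ which bounds the degrees of the points of $V\setminus V_0$ and
of the fibers of $V_0\to A$. Let $\ell>\delta$ be large enough for (1), and let $L/K$ be of degree
$\ell^n$ with $A(L)=A(K)$. Every element of $V(L)$ then lies over a closed point of $V$ of degree at
most $\delta$. This degree divides $\ell^n$, so it equals $1$, and $V(L)=V(K)$. If $V$ is a curve as
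in the statement, let $X$ be its smooth projective model and $D$ a $K$-rational divisor on $X$ of
degree $m>0$. Then $x\mapsto mx-D$ is a finite morphism from $X$ to its Jacobian, and we take $V_0$
to be the smooth locus of $V$.

For (3), let $A_1,A_2,\ldots$ represent all isomorphism classes of abelian varieties over $K$, and
put $K_0=K$. Given a finite abelian extension $K_{i-1}/K$, apply (1) to the Weil restriction
$$\Res_{K_{i-1}/K}\bigl((A_1\times\cdots\times A_i)_{K_{i-1}}\bigr).$$
We obtain a cyclic extension $L_i/K$, of prime degree greater than $[K_{i-1}:K]$, over which this
abelian variety has no new points. Then $K_i=K_{i-1}\otimes_KL_i$ is a field, abelian over $K$, and
$A_j(K_i)=A_j(K_{i-1})$ for all $j\le i$. Let $K_\infty=\bigcup_iK_i$. For every $j$, the group
$A_j(K_\infty)=A_j(K_{j-1})$ is finitely generated by the Mordell--Weil theorem.

Finally, let $B$ be an abelian variety over a finite extension $K'$ of $K_\infty$. There is a finite
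extension $K''$ of $K$ in $K'$ such that $K'=K''K_\infty$ and $B$ has a model $B''$ over $K''$. As
$K'$ is a direct factor of $K''\otimes_KK_\infty$, the group $B(K')$ is a direct factor of
$(\Res_{K''/K}B'')(K_\infty)$, which we have just shown to be finitely generated.
\end{proof}

\end{document}
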